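\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rb}{\mathbb{R}^{e}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
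\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator*{\colim}{colim}

\title{Stable higher scissors congruence and the Dennis trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The higher scissors congruence groups $K_m(E^n)$ are the algebraic $K$-groups of Euclidean polytopes. They can be expressed as twisted homology groups of the Euclidean isometry groups, but this homology is hard to compute.

In this paper we determine these groups, for every $m$, after stabilizing by products with the unit interval. They form a free graded-commutative $\R$-algebra. Its generators are K\"ahler differentials of $\R$, the kernel of the Dennis trace on the $K$-theory of inner product spaces, and indecomposable classes in higher spherical scissors congruence. Each dilation eigenspace stabilizes in an explicit linear range, so the computation applies in finite dimensions.

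We also show that the trace from scissors congruence to group homology fits into an exact sequence with the Dennis trace, and we construct a complete system of invariants for the stable groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two polytopes in Euclidean space $E^n$ are scissors congruent if they can be assembled from the same finite collection of polytopal pieces. Area decides this relation in the plane. In dimensions three and four it is decided by volume together with the Dehn invariant, by theorems of Sydler and Jessen \cite{sydler,jessen}. The homological approach of Dupont and Sah \cite{ds} explains why the absolute K\"ahler differentials $\Omega^j=\Omega^j_{\R/\Q}$ take part in this story: the cokernel $\Omega^1$ of the Dehn invariant is a twisted homology group of $O(3)$. See also \cite{cath82}, and \cite{goncharov} for a conjectural extension to all dimensions.

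Zakharevich \cite{zak} realized the scissors congruence group as the first of a sequence of $K$-groups, which we write $K_m(E^n)$. The higher groups describe the dissections themselves. Indeed, the homology of the group of self-dissections of any nonempty polytope in $E^n$ is the free graded-commutative algebra on the groups $K_m(E^n)$ with $m\geq 1$ \cite[Corollary F]{klmms}.

Bohmann, Gerhardt, Malkiewich, Merling and Zakharevich \cite{bgmmz} began the study of these groups by trace methods. With the Dennis trace of a ring as their model, they built from the volume a trace map to group homology. Composed with the projection of the isometry group onto $O(n)$, it is a map
\[ \tr\colon K_m(E^n)\longrightarrow H_m(O(n);\R). \]
Malkiewich \cite{mal} used their homotopy orbit theorem to identify $K_m(E^n)$ with the homology of the isometry group with coefficients in the module of polytopes. He posed the computation of these groups as the higher version of Hilbert's third problem \cite[Problem 1.3]{mal}, and solved it for $n=1$; see also \cite{lemann}. For $n=2$ the problem reduces to the homology of $O(2)$ \cite{klmms}. A Dennis trace for assemblers is studied in \cite{ab}. We know of no earlier computation of the higher groups of real Euclidean space in large dimensions.

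In this paper we solve the stable form of this problem. The cartesian product of polytopes makes $\bigoplus_{m,n}K_m(E^n)$ a ring. Let $u\in K_0(E^1)$ be the class of $[0,1]$, and set
\[ K_m(E^\infty)=\colim\big(K_m(E^1)\xrightarrow{u}K_m(E^2)\xrightarrow{u}\cdots\big). \]
Each $K_m(E^n)$ is the direct sum of subgroups $K_m(E^n)_c$, on which dilation by a positive integer $\lambda$ acts as $\lambda^{n-c}$. We call $c$ the \emph{coweight}. It is even, may be negative, and is preserved by $u$. So $K_*(E^\infty)$ is a bigraded algebra over $K_0(E^\infty)_0=\R$.

The answer has three ingredients.
\begin{itemize}
\item For $m\geq1$, let $K^+_m$ be the $m$th rational $K$-group of the groupoid of real inner product spaces. Equivalently, it is the space of indecomposables in $H_m(O(\infty);\Q)$. The Dennis trace of the ring $\R$ gives a map $D\colon \R\otimes K_m^+\to\Omega^m$.
\item For a rotation $\theta\in SO(2)$, let $\omega(\theta)=\cos\theta\,d(\sin\theta)-\sin\theta\,d(\cos\theta)\in\Omega^1$. This extends multiplicatively to maps $\omega\colon\R\otimes\Lambda^jSO(2)\to\Omega^j$.
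\item The reduced spherical groups $\widetilde K_m(S^{c-1})\otimes\Q$ form a ring under the join. Let $Q\widetilde K_m(S^{c-1})$ denote its indecomposables.
\end{itemize}

\begin{thm}[The stable groups]\label{main}
There is an isomorphism of bigraded $\R$-algebras
\[ K_*(E^\infty)\cong\Sym_\R(W), \]
where the part of $W$ in degree $m$ and coweight $c$ is
\[ W_{m,c}=\begin{cases}
\Omega^m & c=-2,\ m\geq2\text{ even},\\
\ker\big(\R\otimes K_m^+\xrightarrow{D}\Omega^m\big)\oplus\Omega^{m+1} & c=0,\ m\geq 2\text{ even},\\
\R\otimes K_m^+ & c=0,\ m\geq1\text{ odd},\\
\ker\big(\R\otimes\Lambda^{m+1}SO(2)\xrightarrow{\omega}\Omega^{m+1}\big) & c=2,\ m\geq0\text{ even},\\
\R\otimes Q\widetilde K_m(S^{c-1}) & c\geq4\text{ even},\ m\geq 0,\\
0&\text{otherwise.}
\end{cases} \]
\end{thm}

\begin{thm}[Stability]\label{stability}
The map $u\colon K_m(E^n)_c\to K_m(E^{n+1})_c$ is an isomorphism for $n\geq 3m+\frac32c+4$.
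\end{thm}

For instance, $K_2(E^n)_{-2}\cong\Omega^2$ for $n\geq7$, and $K_3(E^n)_0\cong\R\otimes K_3^+$ for $n\geq 13$. The second group is a form of the Bloch group; see Example \ref{lowdegree}.

The proof shows that the trace of \cite{bgmmz} is more than an analogue of the Dennis trace. The two are consecutive maps in an exact sequence. It also shows which further invariants are needed to detect every class.

\begin{thm}[Traces]\label{traces}
For every $m\geq 1$ the sequence
\[ K_m(E^\infty)\xrightarrow{\ \tr\ }\R\otimes K_m^+\xrightarrow{\ D\ }\Omega^m \]
is exact, where the first map is the trace followed by projection to indecomposables. The map $D$ is onto for even $m$ and zero for odd $m$. Moreover, there is an injective ring homomorphism
\[ \Theta\colon K_*(E^\infty)\longrightarrow\cS\otimes H_*(O(\infty);\Q)\otimes\bigoplus_{c\geq0}\widetilde K_*(S^{c-1}), \qquad
\cS=\Sym_\R\Big(\bigoplus_{m\geq2\ \mathrm{even}}(\Omega^m\oplus\Omega^{m+1})[m]\Big). \]
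\end{thm}

The second component of $\Theta$ is $\tr$, and the third is a derived Dehn invariant. The first is a new trace map, with values in differential forms.

Zakharevich conjectured that $K_1(E^n)=0$; see \cite[Conjecture E]{klmms}. Stably, this turns out to be a statement about spheres.

\begin{cor}\label{k1}
The group $K_1(E^\infty)$ vanishes if and only if $\widetilde K_1(S^n)\otimes\Q=0$ for all $n$.
\end{cor}

Here is the idea of the proof. The main term in $K_*(E^n)_c$ is the homology of $O(n)$ with coefficients in $\Lambda_\Q^{n-c}(\R^n)$, twisted by the determinant. The polynomial degree of these coefficients grows with $n$, so the known results on stable homology \cite{ds,djament} do not apply. The coefficients do have a filtration whose layers are polynomial of fixed degree, but it is unclear that its spectral sequence converges. We therefore filter the \emph{cotangent complex} of the scissors congruence ring at the point given by volume. There the Solomon--Tits theorem forces convergence, only three layers are nonzero, and the only differential is the Dennis trace. We then construct enough maps to free algebras to recover the ring from its cotangent complex.

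\begin{rmk}
The theorems do not determine $K_m(E^n)_c$ outside the stable range. They also take the groups $K_m^+$ and $Q\widetilde K_m(S^{c-1})$ as given. The latter cannot be avoided, since Theorem \ref{main} shows that these groups occur in the answer. The isomorphism of Theorem \ref{main} depends on choices.

Several ingredients come from earlier work. The flag complexes with exterior power coefficients are due to Dupont \cite{dup82}. The role of bar constructions in scissors congruence appears in \cite{cath03,cz}; see \cite{kkmmw} for the spherical Hopf algebra in higher degrees. Lemma \ref{contraction} is a form of results of Djament \cite{djament}. The use of a vanishing line for a bar construction to prove stability follows \cite{gkrw}.
\end{rmk}

\subsection{Conventions and notations}
All groups are discrete. We work in the derived $\infty$-category of $\Q$-vector spaces, with homological grading and an auxiliary grading by coweight. Tensor products and quotients are derived, and unlabeled tensor products are over $\Q$. An \emph{algebra} is a commutative differential graded algebra unless we say otherwise, and $\Sym$ is the free algebra. We write $\Rb=\R\otimes\R$ and let $I\subset\Rb$ be the kernel of multiplication. An $\Rb$-module is an $\R$-bimodule. By the Hochschild--Kostant--Rosenberg theorem \cite{loday},
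\[ \Tor_j^{\Rb}(\R,\R)=\Omega^j,\qquad\text{and hence}\qquad\Tor_{j-1}^{\Rb}(\R,I)=\Omega^j\quad(j\geq1). \]

\section{Coefficient systems and scissors congruence $K$-theory}

In this section we give an algebraic model for the scissors congruence groups of all dimensions at once.

\begin{df}
Let $\C$ be the groupoid of finite-dimensional real inner product spaces, under orthogonal sum. A \emph{coefficient system} is a functor $M$ from $\C$ to chain complexes. Coefficient systems have the convolution product
\[ (M\circledast N)(V)=\bigoplus_{U\subseteq V}M(U)\otimes N(U^\perp), \]
whose unit $\one$ is supported at $V=0$. An algebra for this product is a lax symmetric monoidal functor. The \emph{homotopy orbits} of $M$ are
\[ |M|=\bigoplus_{n\geq0}M(\R^n)_{hO(n)}. \]
We call the grading by $n$ the \emph{dimension}.
\end{df}

The functor $|-|$ is symmetric monoidal. Its right adjoint sends $X$ to the constant system $\underline X$, so algebra maps $|M|\to X$ correspond to algebra maps $M\to\underline X$.

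\begin{df}
Let $o(V)$ be the rational orientation line of $V$, placed in degree $-\dim V$, and let
\[ T(V)=\Sym_\Q(V[1])\otimes o(V). \]
The summand $\Lambda^q_\Q V$ of $T(V)$ is given coweight $c=\dim V-q$, so it lies in degree $-c$. Both $o$ and $T$ are strong symmetric monoidal, and $o\subset T$ is the part with $q=0$. Define algebras
\[ \cR=|o|,\qquad\E=|T|,\qquad\K=\E\otimes_\cR\Q,\qquad\A=\Q\otimes_\cR\Q, \]
where $\cR\to\Q$ kills all positive dimensions.
\end{df}

We use the following results of \cite[Theorems 1.6, 1.7 and 1.9]{mal}, which rest on \cite{bgmmz}. Let $V=\R^n$ with $n\geq1$, and let $\Pt(V)$ be the group generated by polytopes in $V$ modulo subdivision. Then $K_m(E^n)$ is a rational vector space, and
\[ K_m(E^n)\cong H_m(V\rtimes O(V);\Pt(V)),\qquad
\widetilde K_m(S^{n-1})\otimes\Q\cong H_m(O(V);\St(V)\otimes\det). \]
Here $\St(V)$ is the rational Steinberg module. Furthermore $\Pt(V)\otimes\Q\simeq X(V)\otimes o(V)$, where $X(V)$ is the rational chain complex spanned in degree $r$ by the flags $A_0\subsetneq\dots\subsetneq A_r=V$ of nonempty affine subspaces. We take the ring structures on these groups to be those induced by the product and the join on the coefficients.

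\begin{prop}\label{model}
There are isomorphisms of rings, the first preserving coweight,
\[ H_*(\K)\cong\Q\oplus\bigoplus_{n\geq1}K_*(E^n),\qquad H_*(\A)\cong\bigoplus_{n\geq0}\widetilde K_*(S^{n-1})\otimes\Q. \]
\end{prop}

\begin{proof}
A convex polytope corresponds in $X(V)$ to the signed sum of its complete flags of faces. The flags of faces of a product are the shuffles of flags of faces of the factors. So the product of polytopes corresponds to the shuffle product on $X$.

Each translation orbit of affine flags contains exactly one flag $U_0\subsetneq\dots\subsetneq U_r=V$ of linear subspaces, and its stabilizer is $U_0$. The formula $[v_1|\cdots|v_q]\mapsto\frac1{q!}v_1\wedge\dots\wedge v_q$ defines a quasi-isomorphism $C_*(BU_0;\Q)\to\Sym_\Q(U_0[1])$, which is natural and respects shuffle products. Therefore $X(V)_{hV}\otimes o(V)$ is multiplicatively equivalent to the total complex
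\[ \bigoplus_{U_0\subsetneq\dots\subsetneq U_r=V}\Sym_\Q(U_0[1])\otimes o(V)[r]. \]
This is the value at $V$ of the normalized bar construction for $T\circledast_o\one$, whose homotopy orbits are $\K$. Dilation by $\lambda$ acts on $\Lambda^q_\Q U_0$ by $\lambda^q$, so the two notions of coweight agree.

In the same way, $\one\circledast_o\one$ is the complex of flags with $U_0=0$. By the Solomon--Tits theorem its value at $V$ is $\St(V)\otimes\det$ in degree zero.
\end{proof}

We choose signs so that $[0,a]$ corresponds to $a\in\Lambda^1_\Q\R$. The central element $-1\in O(V)$ acts on the coweight $c$ part of each of the systems above by $(-1)^c$. Hence $\cR$, $\E$, $\K$ and $\A$ have homology only in even coweights.

\begin{df}
The \emph{height} of a class of degree $m$ and even coweight $c$ is $d=m+c/2$.
\end{df}

\begin{lem}\label{shape}
The homology of $\K$ lies in heights $d\geq0$. In height zero it is the subring $\Gamma=\Q\oplus u\R[u]$ of $\R[u]$.
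\end{lem}

\begin{proof}
We have $m\geq0$ by Proposition \ref{model}, and $m+c\geq0$ already on chains. So $d\geq0$, with equality only if $m=c=0$. It is classical that $K_0(E^n)_0$ is spanned by boxes and is identified with $\R$ by the volume \cite{sah79,dupbook}.
\end{proof}

\begin{df}\label{volume}
The determinant $\Lambda_\Q^{\dim V}V\to\Lambda_\R^{\dim V}V$ defines an algebra map $T\to\underline\R$. On $o$ it factors through $\one$. We obtain algebra maps
\[ \E\longrightarrow\K\xrightarrow{\ \tr\ }|\underline\R|\longrightarrow\R, \]
and we write $\varepsilon$ for each of the resulting maps to $\R$.
\end{df}

On $H_0(\K)$ the map $\varepsilon$ is a multiplicative invariant of coweight zero that sends $[0,a]$ to $a$, so it is the volume. An equivariant map $\Pt(V)_{hV}\to\R$ is determined by its effect on $H_0$. Thus $\tr$ is the map on homotopy orbits induced by the volume, which is the trace of \cite{bgmmz}.

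Finally, let $\sigma\in H_0(O(1);\Q)$ be the generator, and put
\[ \E^\infty=\E/(u-1),\qquad\K^\infty=\K/(u-1)=\E^\infty\otimes_\cR\Q,\qquad\cH=|\underline\Q|/(\sigma-1). \]
Then $H_*(\K^\infty)=K_*(E^\infty)$ and $H_*(\cH)=H_*(O(\infty);\Q)$. The homologies of $\cH$ and $\A$ are connected commutative Hopf algebras over $\Q$, so they are free \cite{mm}. An algebra with free homology is equivalent to its homology. Hence
\[ \cH\simeq\Sym(K^+_*),\qquad\A\simeq\Sym\Big(\bigoplus_{c\geq2}Q\widetilde K_*(S^{c-1})\Big). \]

\section{Cotangent fibers}

In this section we collect the facts about cotangent complexes that we need.

\begin{df}
For an augmented algebra $X$ over a field $k$ of characteristic zero, the \emph{cotangent fiber} is $\ell_k(X)=L_{X/k}\otimes_Xk$. For a $\Q$-algebra $X$ with a map to $\R$, we write
\[ \ell(X)=\ell_\R(X\otimes\R)=L_{X/\Q}\otimes_X\R. \]
For the algebras above, $\ell$ always refers to $\varepsilon$, while $\ell_\Q$ refers to the augmentation that kills positive dimensions.
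\end{df}

These functors preserve pushouts, and $\ell_k(\Sym_kW)=W$. If $X$ is an augmented $\R$-algebra then $\ell(X)=\Omega^1\oplus\ell_\R(X)$. A multiplicative filtration on $X$ induces a filtration on $\ell_k(X)$ with associated graded $\ell_k(\gr X)$. Since the Harrison complex is a natural summand of the bar complex \cite{loday}, the shift $\ell_k(X)[1]$ is a retract of $k\otimes_Xk$, compatibly with gradings and filtrations.

\begin{lem}\label{nakayama}
Let $X\to X'$ be a map of algebras that commutes with given maps to $\R$. Suppose that both have homology in even coweights and in heights $d\geq0$, and that both map isomorphically to $\R$ in height zero. If $\ell(X)\to\ell(X')$ is an equivalence, then so is $X\to X'$.
\end{lem}

\begin{proof}
Height defines a $t$-structure compatible with the tensor product. If the cofiber of $X\to X'$ is nonzero, its lowest homology has positive height. By the Hurewicz theorem for the cotangent complex \cite[\S7.4.3]{lurie}, this is also the lowest homology of $L_{X'/X}\otimes_{X'}\R$. But that complex vanishes by assumption.
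\end{proof}

\begin{lem}\label{rank}
Let $M$ be a strong symmetric monoidal functor from $\C$ to complexes over $k$. For any augmentation $|M|\to k$, the complex $k\otimes_{|M|}k$ has an exhaustive increasing filtration with layers
\[ \big(\St(\R^n)[n]\otimes M(\R^n)\big)_{hO(n)},\qquad n\geq0. \]
If the augmentation kills positive dimensions, the $n$th layer is the summand of dimension $n$. The same holds for $M$ with values in filtered complexes.
\end{lem}

\begin{proof}
Filter $|M|$ by the sums of the terms of dimension at most $n$. On the associated graded, the augmentation kills positive dimensions. So the associated graded of $k\otimes_{|M|}k$ is $|\one\circledast_M\one|$. As $M$ is strong monoidal, the normalized bar construction at $V$ is $M(V)$ tensored with the complex of flags $0=U_0\subsetneq\dots\subsetneq U_r=V$. That complex is equivalent to $\St(V)[\dim V]$.
\end{proof}

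\section{Stable homology with twisted coefficients}

We next compute the stable homology of the orthogonal groups with polynomial coefficients, in a multiplicative form. Let $B_q$ be the direct sum of one copy of $\R^{\otimes q/2}$ for each perfect matching of $\{1,\dots,q\}$; it is zero for odd $q$. Taking inner products along each matching defines an invariant map $V^{\otimes q}\to B_q$ of $\R^{\otimes q}$-modules.

\begin{lem}\label{contraction}
For $V=\R^\infty$, this map induces an isomorphism
\[ H_*(O(\infty);V^{\otimes q})\cong H_*(O(\infty);\Q)\otimes B_q. \]
\end{lem}

\begin{proof}
Let $M$ be the nerve of the group $\Q^q$, a simplicial vector space with $\pi_*M=\Q^q[1]$. Consider the map of simplicial sets
\[ \gamma\colon V\otimes M\to\R\otimes\Sym^2M,\qquad\sum_iv_i\otimes m_i\mapsto\tfrac12\sum_{i,j}\langle v_i,v_j\rangle\,m_im_j. \]
In each simplicial degree its image $P$ consists of the positive semidefinite tensors, and its nonempty fibers are the $O(\infty)$-orbits. Each stabilizer is the pointwise stabilizer of a finite-dimensional subspace, whose inclusion into $O(\infty)$ is a homology isomorphism. Hence $(V\otimes M)_{hO(\infty)}\to BO(\infty)\times P$ is a homology equivalence.

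Now $P$ is a connected simplicial commutative monoid, with degreewise group completion $\R\otimes\Sym^2M$. A commutative monoid and its group completion have equivalent classifying spaces. Taking loop spaces, we see that $P\to\R\otimes\Sym^2M$ is a weak equivalence. So $\gamma$ induces a homology isomorphism on homotopy orbits.

On rational homology, $\gamma$ itself induces a map of coalgebras
\[ \Sym(V\otimes\pi_*M)\to\Sym(\R\otimes\Sym^2\pi_*M). \]
Its projection to the cogenerators is the polarization of $\gamma$, so it is the sum of the contractions along all matchings. The group $(\Q^\times)^q$ acts on $M$, and thus on the homotopy orbit spectral sequences of the source and target of $\gamma$. The part of weight $(1,\dots,1)$ occupies a single row in each. These rows are the two sides of the lemma.
\end{proof}

For a complex $N$ of $\Rb$-modules, regard $V\otimes_\R N$ as a complex of $\R$-vector spaces by the right action on $N$, and put
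\[ G(N)=\big|V\mapsto\Sym_\R(V\otimes_\R N)\big|. \]
We augment this $\R$-algebra by killing $N$ and applying $|\underline\R|\to\R$.

\begin{prop}\label{wick}
There is a natural equivalence $\ell_\R(G(N))\simeq\R\,d\sigma\oplus(\R\otimes K_*^+)\oplus\Sym^2_{\Rb}(N)$.
\end{prop}

\begin{proof}
We may assume that $N$ is cofibrant. The formula $(v\otimes x,w\otimes y)\mapsto(\langle v,w\rangle\otimes1)\,xy$ defines a symmetric pairing on $V\otimes_\R N$ with values in $\Sym^2_{\Rb}N$. Summing over perfect matchings gives an invariant map
\[ \Sym_\R(V\otimes_\R N)\longrightarrow\Sym_\R(\Sym^2_{\Rb}N). \]
It is multiplicative for orthogonal sums, because vectors in different summands pair to zero. We get a map of augmented algebras
\[ G(N)\longrightarrow|\underline\Q|\otimes\Sym_\R(\Sym^2_{\Rb}N). \]
On the $q$th symmetric power, the map of coefficients is obtained from $V^{\otimes q}\to B_q$ by tensoring over $\R^{\otimes q}$ with the flat complex $N^{\otimes_\R q}$ and taking coinvariants of the symmetric group. By Lemma \ref{contraction}, the map of algebras is an equivalence after setting $\sigma=1$. It is therefore an equivalence on cotangent fibers.
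\end{proof}

The cross term for $\R\oplus N$ in this proposition gives a natural map
\[ t_N\colon\Mat_n(N)_{hO(n)}=(V\otimes_\R N\otimes_\R V)_{hO(V)}\longrightarrow\R\otimes_{\Rb}N, \]
where $V=\R^n$. By the proof above, it is surjective on homology in the colimit over $n$.

\begin{lem}\label{morita}
The map $t_N$ induces the Morita trace
\[ H_*(O(n);\Mat_n(N))\to\HH_*(\Mat_n(\R);\Mat_n(N))\cong\HH_*(\R;N). \]
In particular, the restriction of $t_\R$ to scalar matrices is the Dennis trace $D$.
\end{lem}

\begin{proof}
Both maps come from natural transformations between colimit-preserving functors of $N$. They are therefore determined by the maps of $\Rb$-modules $(V\otimes V)_{hO(V)}\to\R$ that they give for $N=\Rb$. The source is connective and the target is in degree zero, so these are determined on $H_0$. There both are the inner product. The last assertion is the definition of the Dennis trace on group homology \cite{loday}.
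\end{proof}

\begin{lem}\label{torus}
The map $D\colon H_j(O(n);\R)\to\Omega^j$ is zero for odd $j$, and is onto for even $j$ if $n\geq2$. For odd $j$, let $\rho\in\Mat_2(\R)$ be the rotation by a right angle. Then
\[ \R\otimes\Lambda^jSO(2)=H_j(O(2);\R\rho)\xrightarrow{\ t_\R\ }\Omega^j \]
is a nonzero multiple of $\omega$, and is onto.
\end{lem}

\begin{proof}
The interchange of the two factors of $\R\otimes_{\Rb}\R$ is an algebra automorphism that acts by $-1$ on $\Tor_1$. So it acts on $\Omega^j$ by $(-1)^j$. By construction $t_\R$ carries transposition of matrices to this interchange. Since scalar matrices are symmetric, $D$ vanishes in odd degrees.

For the rest, extend scalars to $\mathbb C$, where $SO(2)$ is diagonal with characters $e^{\pm i\theta}$ and $d\log e^{i\theta}=i\omega(\theta)$. On the class $\theta_1\wedge\dots\wedge\theta_j$ with coefficient $\operatorname{diag}(z_+,z_-)$, the Morita trace is
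\[ \big(z_++(-1)^jz_-\big)\,i^j\,\omega(\theta_1)\wedge\dots\wedge\omega(\theta_j), \]
up to a nonzero constant depending only on $j$. Take $z_\pm=1$ for even $j$, and $z_\pm=\pm i$ for odd $j$. Surjectivity holds because the forms $\omega(\theta)=d(\tan\theta)/(1+\tan^2\theta)$ span $\Omega^1$.
\end{proof}

\section{The Dennis trace as a differential}

In this section we compute the cotangent fibers of $\E^\infty$ and $\K^\infty$. The exact sequence
\[ 0\to V\otimes_\R I\to V\otimes\R\to V\to0 \]
gives a decreasing filtration $F^b$ of $T(V)\otimes\R=\Sym_\R((V\otimes\R)[1])\otimes o(V)$. Here $F^b$ is spanned by the monomials with at least $b$ factors in $V\otimes_\R I$. This makes $T\otimes\R$ a strong symmetric monoidal functor to filtered complexes over $\R$, and $\varepsilon$ kills $F^1$. Thus $\ell(\E)$ is filtered.

The following estimate is the reason for working with the cotangent fiber.

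\begin{lem}\label{converge}
The homology of $F^b\ell(\E)$ lies in degrees at least $b-1$.
\end{lem}

\begin{proof}
The complex $\St(V)[\dim V]\otimes F^b(T(V)\otimes\R)$ lies in degrees at least $b$, because the shift by $\dim V$ cancels the degree of $o(V)$. By Lemma \ref{rank}, so does $F^b(\R\otimes_{\E\otimes\R}\R)$. This contains $F^b\ell(\E)[1]$ as a retract.
\end{proof}

\begin{prop}\label{cotE}
The complex $\ell(\E^\infty)$ is concentrated in coweights $-2$, $0$ and $2$.
\begin{enumerate}
\item In coweight $-2$ its homology is $\bigoplus_{j\geq2\ \mathrm{even}}\Omega^j[j]$.
\item In coweight $2$ its homology is $\bigoplus_{j\ \mathrm{odd}}\Omega^j[j-2]$.
\item In coweight $0$ there is a long exact sequence
\[ \cdots\to\Omega^{m+1}\to H_m(\ell(\E^\infty))_0\xrightarrow{\ \tr\ }\R\otimes K_m^+\xrightarrow{\ D\ }\Omega^m\to\cdots\to\Omega^1\to H_0(\ell(\E^\infty))_0\to0, \]
and there is no homology in negative degrees.
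\end{enumerate}
\end{prop}

\begin{proof}
Contraction with the volume element is a symmetric monoidal isomorphism
\[ \Sym_\R(V[-1])\cong\Sym_\R(V[1])\otimes o(V). \]
It identifies the augmented algebra $\gr(\E\otimes\R)$ with $G(N)$, where $N=\R[-1]\oplus I[1]$, and it takes $u$ to $\sigma$. The summand $\R[-1]$ has coweight $1$ and filtration $0$. The summand $I[1]$ has coweight $-1$ and filtration $1$. By Proposition \ref{wick}, the only layers of $\ell(\E)$ are
\[ \gr^0=\R\,du\oplus(\R\otimes K_*^+)\oplus\Sym^2_{\Rb}(\R[-1]),\qquad\gr^1=\R\otimes_{\Rb}I,\qquad\gr^2=\Sym^2_{\Rb}(I[1]). \]
Hence $F^3\ell(\E)\simeq F^b\ell(\E)$ for all $b\geq3$, and this vanishes by Lemma \ref{converge}. Passing from $\E$ to $\E^\infty$ removes the summand $\R\,du$.

Recall that the interchange acts on $\Tor_j^{\Rb}(\R,\R)$ by $(-1)^j$. So the homology of $\Sym^2_{\Rb}(\R[-1])$ consists of the odd forms, shifted down by two. This is (2). Likewise the homology of $\Sym^2_{\Rb}(\R)$ consists of the even forms. Since $I[1]$ is the cofiber of $\Rb\to\R$ and $\Sym^2_{\Rb}(\Rb[1])=0$, the complex $\Sym^2_{\Rb}(I[1])$ is the cofiber of the map $\R\to\Sym^2_{\Rb}(\R)$ that includes $\Omega^0$. This is (1).

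For (3), we must identify the connecting map from $\gr^0$ to $\gr^1$ in coweight zero. Let $V=\R^n$. The coweight zero part of $(T(V)\otimes\R)/F^2$ is an extension of $\R$ by $\Hom_\R(V,V\otimes_\R I)=\Mat_n(I)$. An $\R$-linear section $s$ of $V\otimes\R\to V$ gives an element $\Lambda^ns$ of this extension lying over $1$, and modulo $F^2$ this element is an affine function of $s$. The extension is therefore the pullback of
\[ 0\to\Mat_n(I)\to\Mat_n(\Rb)\to\Mat_n(\R)\to0 \]
along the inclusion of the scalar matrices.

The universal derivation $\E\otimes\R\to\ell(\E)$ is a filtered map. In coweight zero and positive degrees, it induces on $\gr^0$ the projection of $\bigoplus_nH_*(O(n);\R)$ onto $\R\otimes K_*^+$. On $\gr^1$ it is $t_I$. By the naturality of $t_N$ in $N$, the connecting map is $t_\R$ on scalar matrices, followed by the isomorphism $\Tor_m^{\Rb}(\R,\R)\cong\Tor^{\Rb}_{m-1}(\R,I)$. By Lemma \ref{morita}, this is $D$.
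\end{proof}

\begin{cor}\label{cotK}
The homology of $\ell(\K^\infty)$ is $\Omega^1\oplus W$, where $\Omega^1$ has degree and coweight zero and $W$ is as in Theorem \ref{main}. The map $\ell(\E^\infty)\to\ell(\K^\infty)$ is an equivalence in coweights $c\leq0$. In coweights $c\geq2$, the boundary map $\ell(\K^\infty)\to\ell(\cR)[1]\simeq\ell(\A)$ is injective on homology.
\end{cor}

\begin{proof}
There is a cofiber sequence $\ell(\cR)\to\ell(\E^\infty)\to\ell(\K^\infty)$, and $\ell(\cR)$ lies in coweights $c\geq2$. For $c\leq0$ the result follows from Proposition \ref{cotE} and Lemma \ref{torus}. For $c\geq4$ the middle term vanishes.

For $c=2$, the complex $\ell(\cR)$ is $\R\otimes o(\R^2)_{hO(2)}$. Its homology is $\R\otimes\Lambda^jSO(2)$ in degree $j-2$, for odd $j$. Under the contraction isomorphism, the generator of $o(\R^2)$ corresponds to $e_1\wedge e_2$, which is a multiple of the matrix $\rho$. By Lemma \ref{torus}, the map to $\ell(\E^\infty)$ is therefore a nonzero multiple of the surjection $\omega$ in each degree.
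\end{proof}

\section{A trace map to differential forms}

The forms in $W$ of coweights $0$ and $-2$ are invisible to $\cH$ and $\A$. In this section we construct a map to a free algebra that detects them. Put
\[ Z=\bigoplus_{j\geq3\ \mathrm{odd}}\Omega^j[j-1]\quad\text{in coweight }0,\qquad
Y=\bigoplus_{j\geq2\ \mathrm{even}}\Omega^j[j]\quad\text{in coweight }{-2}. \]
Let $\cS_0=\Sym_\R(Z)$, with augmentation ideal $\cS_+$, and let $\cS=\Sym_\R(Z\oplus Y)$. These algebras lie in even degrees.

The map will be a volume, measured after deforming the action of the real scalars. The deformation is a derived one-dimensional representation of $\R$, as in \cite{bkr}. Let $\phi\colon\R\to\cS_0$ be a map in the $\infty$-category of \emph{associative} $\Q$-algebras that lifts the identity of $\R$. Let $\cS_\phi$ denote $\cS_0$ as a bimodule, with $\R$ acting on the left through $\phi$ and $\cS_0$ acting on the right by multiplication. The unit $\Rb\to\cS_\phi$ lifts the multiplication $\Rb\to\R$. It therefore induces a map of $\Rb$-modules $I\to\cS_+\to\cS_+/\cS_+^2=Z$, and so a map
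\[ \delta_\phi\colon\R\otimes_{\Rb}I\longrightarrow Z. \]
As the source and target of $\phi$ are commutative, $\phi^{\op}$ is another map $\R\to\cS_0$.

\begin{lem}\label{selfdual}
There is a map $\phi$ as above such that $\phi\simeq\phi^{\op}$, and such that $\delta_\phi$ is an isomorphism on homology in positive even degrees.
\end{lem}

\begin{proof}
Let $\{x_i\}$ be an ordered transcendence basis of $\R$, and let $P=\Q[x_i]$. The cobar construction of the exterior coalgebra is a free associative resolution $\widetilde P\to P$. It has a generator $x_J$ of degree $|J|-1$ for each nonempty finite set $J$ of indices. The differential of $x_J$ is a signed sum of the commutators $[x_{J'},x_{J''}]$ with $J=J'\sqcup J''$. So $x_J\mapsto(-1)^{|J|-1}x_J$ extends to an anti-automorphism $\iota$ of $\widetilde P$ that commutes with the differential and covers the identity of $P$.

Define $\phi_0\colon\widetilde P\to\cS_0$ as follows. Send $x_{\{i\}}$ to $x_i$. If $|J|\geq3$ is odd, send $x_J$ to the basis element $\bigwedge_{i\in J}dx_i$ of $Z$. If $|J|$ is even, send $x_J$ to zero. This is a chain map because commutators vanish in $\cS_0$, and it satisfies $\phi_0\iota=\phi_0$. It thus represents a map $P\to\cS_0$ that is homotopic to its opposite over $\R$.

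Let $I_P$ be the kernel of multiplication on $P^e=P\otimes P$. By the Hochschild--Kostant--Rosenberg theorem, $\R\otimes_{P^e}I_P\to\R\otimes_{\Rb}I$ is an equivalence. Hence $P$ and $\R$ have the same spaces of associative derivations with values in any complex of $\R$-vector spaces. The Postnikov tower of $\cS_0$ consists of square-zero extensions by such complexes. By induction along this tower, restriction to $P$ is an equivalence between the spaces of maps $\R\to\cS_0$ and $P\to\cS_0$ over $\R$. So $\phi_0$ extends to a map $\phi$, and $\phi\simeq\phi^{\op}$.

Finally, compute $\R\otimes_{P^e}I_P$ from $\widetilde P$. It has one basis element for each $x_J$, and its differential is zero, since a derivation into a symmetric bimodule kills commutators. The map $\delta_\phi$ sends this basis element to the component of $\phi_0(x_J)$ in $Z$. In each positive even degree it takes a basis to a basis.
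\end{proof}

Fix such a $\phi$. For $V\in\C$ of dimension $n$, the $\cS_0$-module $V_\phi=V\otimes_\R\cS_\phi$ is free of rank $n$. Its determinant
\[ \cL(V)=\Sym^n_{\cS_0}(V_\phi[1])\otimes o(V) \]
is a symmetric monoidal functor from $\C$ to invertible $\cS_0$-modules. The volume element identifies $\cL\otimes_{\cS_0}\R$ with $\underline\R$.

\begin{lem}\label{trivial}
This identification lifts to a symmetric monoidal equivalence $\cL\simeq\underline{\cS_0}$.
\end{lem}

\begin{proof}
The dual of $V_\phi$ is $(V^*)_{\phi^{\op}}$. The inner product and the homotopy $\phi\simeq\phi^{\op}$ identify it with $V_\phi$, naturally and compatibly with direct sums. Taking determinants, $\cL\otimes_{\cS_0}\cL$ is trivial as a symmetric monoidal functor.

Such functors are classified by the group $[K(\C),\pic(\cS_0)]$ of homotopy classes of maps to the Picard spectrum. The maps $\R\to\cS_0\to\R$ give a splitting $\pic(\cS_0)\simeq\pic(\R)\times\Pi$. The homotopy groups of $\Pi$ are those of $\cS_+[1]$, so $[K(\C),\Pi]$ is a rational vector space. The class of $\cL$ lies in this summand and is killed by $2$, so it is zero. We correct any trivialization by an automorphism extended from $\R$ to give it the required reduction.
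\end{proof}

\begin{prop}\label{forms}
There is an algebra map $f\colon\E\to\cS$ lifting $\varepsilon$, with the following effect on the homology of cotangent fibers. In coweight $-2$ it is an isomorphism onto $Y$. In coweight $0$ it carries the subspaces $\Omega^{m+1}$ of Proposition \ref{cotE}(3), for even $m\geq2$, isomorphically onto $Z$.
\end{prop}

\begin{proof}
The map $V\otimes\R=V\otimes_\R\Rb\to V_\phi$ induces a multiplicative map
\[ T(V)\otimes\R\longrightarrow\Sym_{\cS_0}(V_\phi[1])\otimes o(V). \]
The target lies in coweights $c\geq0$, so its projection to the coweight zero part $\cL(V)$ is multiplicative as well. With Lemma \ref{trivial} we obtain an algebra map $T\otimes\R\to\underline{\cS_0}$, and hence a map $f_0\colon\E\to\cS_0$ lifting $\varepsilon$.

The unit $\Rb\to\cS_\phi$ takes $I$ to $\cS_+$. So $T\otimes\R\to\underline{\cS_0}$ is a filtered map, for the filtration of $\cS_0$ by the powers of $\cS_+$. On $\gr^1$ in coweight zero it is the derivative of the determinant, namely $\Mat_n(I)\to\Mat_n(Z)$ followed by the matrix trace. On homotopy orbits this is $\delta_\phi\circ t_I$, by the naturality of $t_N$. Since $t_I$ is stably onto, the map from $\gr^1\ell(\E)=\R\otimes_{\Rb}I$ to $Z$ agrees with $\delta_\phi$ on homology. Lemma \ref{selfdual} now gives the assertion in coweight zero.

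It remains to lift $f_0$ to $\cS$. Let $L=L_{\E/\Q}\otimes_\E\cS_0$. Each of its coweight summands $L_c$ is an $\cS_0$-module concentrated in degrees at least $-c$, and $L\otimes_{\cS_0}\R=\ell(\E)$. By Proposition \ref{cotE} and Nakayama's lemma, $L_c=0$ for $c<-2$, and $L_{-2}$ has a minimal model with generators $Y$. Both $Y$ and $\cS_0$ are even, so this model has zero differential. Thus $L_{-2}\simeq\cS_0\otimes_\R Y$.

This equivalence is a derivation of $\E$. It lifts $f_0$ to $\cS/(Y)^2=\cS_0\oplus(\cS_0\otimes_\R Y)$, with the required effect in coweight $-2$. For $r\geq2$, the obstruction to lifting from $\cS/(Y)^r$ to $\cS/(Y)^{r+1}$ is a map out of $L_{-2r}=0$. The limit of this tower of graded algebras is $\cS$, so we obtain $f$.
\end{proof}

\section{The stable scissors congruence groups}

We now combine the invariants. The map $f$ corresponds to an algebra map $T\to\underline\cS$. Its homotopy orbits give a map $\E\to\cS\otimes|\underline\Q|$ that sends $u$ to $\sigma$, and so a map $\E^\infty\to\cS\otimes\cH$. The target lies in coweights $c\leq0$, while $\cR$ has a free model generated in positive coweights. The restriction to $\cR$ therefore factors uniquely through $\Q$.

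\begin{df}
Applying $-\otimes_\cR\Q$ to this map defines the \emph{total trace}
\[ \Theta\colon\K^\infty\longrightarrow\cS\otimes\cH\otimes\A. \]
Its projection to $\cS$ extends $f$, and its projection to $\R\otimes\cH$ is $\tr$. Its projection to $\R\otimes\A$ is $\varepsilon\otimes_\cR\Q$, which we call the \emph{derived Dehn invariant}.
\end{df}

On the flag complex of Proposition \ref{model}, the last map takes the volume in $U_0$ and keeps the flag in $U_0^\perp$, just as the Dehn invariant pairs the volume of a face with its angle.

The final step is a standard way of proving that a deformation problem is unobstructed; compare \cite{im}.

\begin{proof}[Proof of Theorem \ref{main}]
The target of $\Theta$ is the free $\R$-algebra on
\[ W'=Z\oplus Y\oplus(\R\otimes K^+_*)\oplus\bigoplus_{c\geq2}\R\otimes Q\widetilde K_*(S^{c-1}). \]
By Corollary \ref{cotK}, $\Theta$ induces a map $\Omega^1\oplus W\to\Omega^1\oplus W'$ on cotangent fibers. Both algebras are connective, and in both $H_0$ lies in coweights $c\geq0$ and is $\R$ in coweight zero. So this map is an isomorphism on the summands $\Omega^1$.

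We claim that $W\to W'$ is injective. In coweights $c\geq2$ it is the boundary map to $\ell(\A)$, which is injective by Corollary \ref{cotK}. In coweight $-2$ it is injective by Proposition \ref{forms}. In coweight $0$, a class with zero image in $\R\otimes K_m^+$ lies in the image of $\Omega^{m+1}$, by Proposition \ref{cotE}(3). This image is zero for odd $m$ by Lemma \ref{torus}, and it injects into $Z$ for even $m$ by Proposition \ref{forms}. This proves the claim.

Choose a bigraded retraction $W'\to W$. The composite
\[ \K^\infty\xrightarrow{\ \Theta\ }\Sym_\R(W')\longrightarrow\Sym_\R(W) \]
is an equivalence on cotangent fibers. Since $W$ lies in positive heights, Lemmas \ref{shape} and \ref{nakayama} show that it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{traces}]
We have just seen that $\Theta$ has a left inverse. As $\K^\infty$ is free, the map $K_m(E^\infty)\to H_m(\ell(\K^\infty))$ is onto for $m\geq1$. So the image of the trace in $\R\otimes K_m^+$ is the image of $H_m(\ell(\K^\infty))_0$. This is the kernel of $D$, by Proposition \ref{cotE}(3) and Corollary \ref{cotK}. The image of $D$ is given by Lemma \ref{torus}.
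\end{proof}

\begin{proof}[Proof of Corollary \ref{k1}]
We have $K_1^+=0$ because $O(n)$ is generated by reflections. Also $\widetilde K_1(S^1)\otimes\Q=0$, since $H_2(O(2);\Q\otimes\det)=0$. So the degree one part of $W$ is $\bigoplus_c\R\otimes Q\widetilde K_1(S^{c-1})$. A free algebra on generators of nonnegative degree vanishes in degree one exactly when it has no generators in that degree. Apply this to $K_*(E^\infty)$ and to $H_*(\A)$.
\end{proof}

\section{Stability}

In this section we prove Theorem \ref{stability}. We index homology by the dimension $n$ and the height $d$. By Lemma \ref{shape}, truncation to height zero is an algebra map $\K\to\Gamma$.

\begin{lem}\label{cells}
As a $\K$-module, $\Gamma$ is obtained from $\K$ by attaching free cells in bidegrees $(n,d)$ with $d\geq2$ and $n\leq3(d-1)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{rank} to $o$ and to $T$. It shows that the homology of $\ell_\Q(\cR)$ and $\ell_\Q(\E)$ satisfies $m+c\geq n-1$. The same then holds for their cofiber $\ell_\Q(\K)$. Since $\K$ is connective we also have $m\geq0$. So $\ell_\Q(\K)$ lies in the range $n\leq2d+1$.

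The element $u\in\Gamma$ is not a zero divisor, and $\Gamma/u=\Q\oplus\R/\Q$ is a square-zero algebra generated in dimension one. The bar construction of $\Gamma/u$ is concentrated where degree equals dimension. Hence $\ell_\Q(\Gamma/u)$ lies on the line $n=d+1$, and so does $\ell_\Q(\Gamma)$.

Let $C=\Gamma\otimes_\K\Q$. Then $\ell_\Q(C)$ is the cofiber of $\ell_\Q(\K)\to\ell_\Q(\Gamma)$. It lies in heights $d\geq2$, because the cofiber of $\K\to\Gamma$ does. By the two estimates above it lies in the range
\[ n\leq\max(2d-1,\,d+1)\leq3(d-1). \]
The range $d\geq2$, $n\leq3(d-1)$ is closed under addition. So it contains the augmentation ideal of the minimal model of $C$, and hence the reduced homology of $C$. The cells of a minimal $\K$-module model of $\Gamma$ correspond to a basis of $H_*(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
We show by induction on $d$ that $H_{n,d}(\K/u)=0$ for $n>3d+1$. This is clear for $d<0$. Let $d\geq0$ and $n>3d+1$, and consider the map
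\[ \K/u\longrightarrow(\K/u)\otimes_\K\Gamma=\Gamma/u. \]
Its target vanishes in dimension $n$, since $n>1$. By Lemma \ref{cells}, its cofiber is filtered by copies of $\K/u$ shifted by bidegrees $(n',d')$ with $d'\geq2$ and $n'\leq3(d'-1)$. In bidegree $(n,d+1)$ such a copy has homology $H_{n-n',\,d+1-d'}(\K/u)$. This vanishes by induction, because $d+1-d'<d$ and $n-n'>3(d+1-d')+1$. So $H_{n,d}(\K/u)=0$.

It follows that, in height $d$, multiplication by $u$ from dimension $n$ to dimension $n+1$ is onto for $n\geq3d+1$ and injective for $n\geq3d+4$. Now substitute $d=m+c/2$.
\end{proof}

\begin{ex}\label{lowdegree}
Let $W_{0,2}=\ker(\R\otimes SO(2)\to\Omega^1)$, which is the group of Dehn invariants of polyhedra in $E^3$ \cite{ds}. Theorems \ref{main} and \ref{stability} give
\begin{align*}
K_2(E^n)_{-2}&\cong\Omega^2&&(n\geq7),\\
K_2(E^n)_0&\cong\ker(\R\otimes K_2^+\to\Omega^2)\oplus\Omega^3\oplus(\Omega^2\otimes_\R W_{0,2})&&(n\geq10),\\
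K_3(E^n)_0&\cong\R\otimes K_3^+&&(n\geq13).
\end{align*}
The groups $K_2^+$ and $K_3^+$ are the conjugation-invariant parts of $K_2(\mathbb C)\otimes\Q$ and $K_3^{\mathrm{ind}}(\mathbb C)\otimes\Q$; see \cite{sah86,dps,dupbook}. The second of these is, rationally, the kernel of the Dehn invariant in the $3$-sphere. So the group that governs Hilbert's third problem in $S^3$ reappears, tensored with $\R$, as a summand of $K_3(E^n)$. On this summand the trace of \cite{bgmmz} is an isomorphism onto $H_3(O(\infty);\R)$.
\end{ex}

\begin{thebibliography}{KKMMW}

\bibitem[AB]{ab} S.~Agarwal and R.~Bilas, \emph{The Dennis trace for assembler $K$-theory}, arXiv:2607.24945.

\bibitem[BKR]{bkr} Y.~Berest, G.~Khachatryan and A.~Ramadoss, \emph{Derived representation schemes and cyclic homology}, Adv. Math. 245 (2013).

\bibitem[BGMMZ]{bgmmz} A.~M. Bohmann, T.~Gerhardt, C.~Malkiewich, M.~Merling and I.~Zakharevich, \emph{A trace map on higher scissors congruence groups}, Int. Math. Res. Not. 2024, no.~18, 12683--12710.

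\bibitem[CZ]{cz} J.~Campbell and I.~Zakharevich, \emph{Hilbert's third problem and a conjecture of Goncharov}, arXiv:1910.07112.

\bibitem[Cat82]{cath82} J.-L. Cathelineau, \emph{Remarques sur l'homologie de $SO(n,\R)$ consid\'er\'e comme groupe discret}, C. R. Acad. Sci. Paris 295 (1982).

\bibitem[Cat03]{cath03} J.-L. Cathelineau, \emph{Scissors congruences and the bar and cobar constructions}, J. Pure Appl. Algebra 181 (2003).

\bibitem[Dja]{djament} A.~Djament, \emph{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012); arXiv:1104.1507.

\bibitem[Dup82]{dup82} J.~L. Dupont, \emph{Algebra of polytopes and homology of flag complexes}, Osaka J. Math. 19 (1982).

\bibitem[Dup01]{dupbook} J.~L. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem[DPS]{dps} J.~L. Dupont, W.~Parry and C.-H. Sah, \emph{Homology of classical Lie groups made discrete, II}, J. Algebra 113 (1988).

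\bibitem[DS]{ds} J.~L. Dupont and C.-H. Sah, \emph{Homology of Euclidean groups of motions made discrete and Euclidean scissors congruences}, Acta Math. 164 (1990), 1--27.

\bibitem[GKRW]{gkrw} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[Gon]{goncharov} A.~B. Goncharov, \emph{Euclidean scissor congruence groups and mixed Tate motives over dual numbers}, arXiv:math/0401354.

\bibitem[IM]{im} D.~Iacono and M.~Manetti, \emph{An algebraic proof of Bogomolov--Tian--Todorov theorem}, in Deformation Spaces, Vieweg+Teubner, 2010.

\bibitem[Jes]{jessen} B.~Jessen, \emph{Zur Algebra der Polytope}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1972).

\bibitem[KKMMW]{kkmmw} I.~Klang, J.~Kuijper, C.~Malkiewich, D.~Mehrle and T.~Wittich, \emph{Higher spherical scissors congruence I: Hopf algebra}, preprint.

\bibitem[KLMMS]{klmms} A.~Kupers, E.~Lemann, C.~Malkiewich, J.~Miller and R.~J. Sroka, \emph{Scissors automorphism groups I: Homological stability and $K$-theory}, arXiv:2408.08081.

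\bibitem[Lem]{lemann} E.~Lemann, \emph{Scissors congruence of the line and the regulator}, arXiv:2505.08676.

\bibitem[Lod]{loday} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.

\bibitem[Lur]{lurie} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mal]{mal} C.~Malkiewich, \emph{On higher scissors congruence}, arXiv:2210.08082.

\bibitem[MM]{mm} J.~Milnor and J.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[Sah79]{sah79} C.-H. Sah, \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.

\bibitem[Sah86]{sah86} C.-H. Sah, \emph{Homology of classical Lie groups made discrete, I}, Comment. Math. Helv. 61 (1986).

\bibitem[Syd]{sydler} J.-P. Sydler, \emph{Conditions n\'ecessaires et suffisantes pour l'\'equivalence des poly\`edres de l'espace euclidien \`a trois dimensions}, Comment. Math. Helv. 40 (1965).

\bibitem[Zak]{zak} I.~Zakharevich, \emph{The $K$-theory of assemblers}, Adv. Math. 304 (2017).

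\end{thebibliography}

\end{document}
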